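\documentclass[10pt, reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title{Stable uniformization by radicals}
\author{Claude}
\date{Autonomous unpublished manuscript}

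\begin{abstract}
A complex variety is uniformized by radicals if it has a generically finite rational map onto projective space with solvable monodromy group. Zariski proved that a very general curve $Y$ of genus $g$ is uniformized by radicals if and only if $g\leq 6$. We prove that the same holds for $Y\times\PP^m$, for every $m$. More precisely, if $g\geq 7$ and $X\to Y$ has rationally connected general fibre, then every map from $X$ with solvable monodromy is a map over $Y$. The proof attaches a Prym variety to a primitive solvable map of any dimension, and bounds its number of moduli.

We also treat products of very general curves of genus at least $11$, and show that the Jacobian of such a curve is not isogenous to the Prym variety of a double cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a complex variety of dimension $n$. A dominant, generically finite rational map $X\dashrightarrow X'$ is \emph{solvable} if the Galois closure of $\CC(X)/\CC(X')$ has solvable Galois group. We say that $X$ is \emph{uniformized by radicals} if it has a solvable map to $\PP^n$. In other words, there are $n$ rational functions on $X$ in terms of which all others can be written using radicals.

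A curve of genus $g\leq 6$ has a map of degree at most $4$ to $\PP^1$, so it is uniformized by radicals. In 1926, answering a question of Enriques, Zariski \cite{Zariski} proved that a very general curve $Y$ of genus $g\geq 7$ is not. He also suggested that no finite cover of a very general curve of large genus is uniformized by radicals. This is now known as Zariski's conjecture. The theorem and the conjecture are the analogues, for radicals, of non-rationality and non-unirationality. Between them lies the analogue of stable rationality: can $Y$ be uniformized by radicals after adjoining auxiliary variables? We show that auxiliary variables never help.

\begin{thm}[Corollary \ref{cor: stable}]\label{intro: stable}
Let $Y$ be a very general curve of genus $g\geq 2$, and let $m\geq 0$. Then $Y\times \PP^m$ is uniformized by radicals if and only if $g\leq 6$.
\end{thm}

Zariski's proof applies only to $m=0$. Indeed, Pirola and Schlesinger \cite[Section 1]{PS} point out that it was not known whether every variety of dimension $n\geq 2$ is uniformized by radicals (see also \cite{BrivioPirola, SS}). Theorem \ref{intro: stable} shows that this fails already for ruled varieties, in each dimension. We deduce it from a description of all solvable maps, with arbitrary target.

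\begin{thm}[Theorem \ref{thm: main}]\label{intro: main}
Let $Y=Y_1\times\dots\times Y_k$ be a very general product of curves. Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $k=1$, and $Y$ has genus at least $7$.
\item $k\geq 2$, and every $Y_i$ has genus at least $11$.
\end{enumerate}
Let $f:X\to Y$ be a surjective morphism from a smooth projective variety, such that every holomorphic form on $X$ of degree $1$, $2$ or $3$ is pulled back from $Y$. Then $f$ factors through every solvable map $X\dashrightarrow X'$.
\end{thm}

The condition on $f$ holds if its general fibre is connected and has no nonzero holomorphic forms of degree $1$, $2$ or $3$. For instance, the fibre may be rationally connected, or a smooth hypersurface of dimension at least $4$. Taking $X=Y$, we see that $Y$ has no solvable map of degree greater than $1$ to any variety. Case (b) relies on the following result.

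\begin{prop}[Proposition \ref{prop: not Prym}]\label{intro: Prym}
The Jacobian of a very general curve of genus at least $11$ is not isogenous to the Prym variety of a double cover of smooth connected curves, ramified or not.
\end{prop}

\begin{remark}
By restricting to a general line in $\PP^n$, one sees that Zariski's conjecture for a curve $Y$ is equivalent to the statement that no variety dominating $Y$ is uniformized by radicals. Theorem \ref{intro: main} proves this for varieties with no further holomorphic forms of degree at most $3$. We do not prove the full conjecture. The bound in (a) is sharp, while the bound in (b) is only what our proof of Proposition \ref{intro: Prym} requires. Some condition on $f$ is needed for the factorisation, as the map $Y\times Y\to\Sym^2Y$ shows.
\end{remark}

\subsection{Methodology and relation to the literature}
Zariski reduces to primitive maps, whose monodromy groups have the form $V\rtimes H$ with $V$ a vector space over $\FF_p$. A nontrivial element of such a group moves at least half of the sheets, so the Riemann--Hurwitz formula leaves too few branch points. This count has been extended to all primitive groups \cite{GS}. It has also been used to find special curves which are not uniformized by radicals, but have a finite cover which is \cite{PS,PRS}. In higher dimension the branch divisor of a rational map has no such bound. Rational maps from products of two very general curves are studied in \cite{BastianelliPirola, LeePirola}, but those results restrict the target, and do not concern the monodromy of maps to rational surfaces.

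We make the same reduction, and then replace the branch divisor by an auxiliary curve. We decompose the $1$-forms of $Y$ into eigenforms for $V$ on the Galois closure. A product of eigenforms belonging to a nontrivial character is detected by a holomorphic form on $X$. If $p$ is odd, this forces products of two eigenforms to vanish. So the eigenforms come from a curve, to which Zariski's count applies.

If $p=2$, we only control products of three eigenforms. We take these on a first order deformation, which gives the adjoint forms of Collino--Pirola and Pirola--Zucconi \cite{CP,PZ}. From their vanishing we again obtain a curve, by an argument in the spirit of Pirola's work on generic Kummer varieties \cite{Pirola}. The Jacobian of $Y$ is then isogenous to the Prym variety of a double cover $C\to D$. To reach genus $7$, we apply the odd case a second time, now to $D$ and a minimal normal subgroup of $H$. For maps of degree $4$, this recovers the trigonal construction of Recillas \cite{Recillas}.

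Proposition \ref{intro: Prym} complements a theorem of Marcucci and Pirola \cite{MP}, by which a very general Prym variety of dimension at least $4$ is not isogenous to a Jacobian.

\subsection{Outline}
Section \ref{sec: preliminaries} collects standard facts on holomorphic forms, moduli and solvable groups. In Section \ref{sec: Prym} we bound the number of moduli of the relevant Prym varieties, and prove Proposition \ref{intro: Prym}. In Section \ref{sec: main} we construct the auxiliary curve for $p=2$ and prove Theorems \ref{intro: stable} and \ref{intro: main}. Section \ref{sec: examples} has two examples showing where the genus bound is used.

\subsection*{Notation}
We work over $\CC$. Curves are smooth, projective and connected unless stated otherwise. For a curve $C$, we write $K_C$ for its canonical class, $T_C$ for its tangent bundle and $J(C)$ for its Jacobian. The symbol $\sim$ denotes isogeny. A \emph{factor} of an abelian variety $A$ is an abelian variety isogenous to an abelian subvariety of $A$.

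\subsection*{Convention}
A product of curves of genera $g_1,\dots,g_k\geq2$ is \emph{very general} if its point in $\mathcal M_{g_1}\times\dots\times\mathcal M_{g_k}$ lies on no proper subvariety defined over $\overline\QQ$. The Jacobians of its factors are then pairwise non-isogenous and have endomorphism ring $\ZZ$. Each factor has gonality $\lfloor (g_i+3)/2\rfloor$ and, if $g_i\geq 4$, Clifford index $\lfloor (g_i-1)/2\rfloor$.

\section{Preliminaries}\label{sec: preliminaries}

\subsection{Holomorphic forms}
Let $E$ be a function field, that is, a finitely generated extension of $\CC$, and let $X$ be a smooth projective model of $E$. We write
\[
\Omega^j(E)=H^0(X,\Omega^j_X),\qquad H^1(E)=H^1(X,\QQ),\qquad \Alb(E)=\Alb(X).
\]
These do not depend on $X$. An inclusion of fields induces injections on $\Omega^j$ and $H^1$. If a finite group $G$ acts on $E$, then $\Omega^j(E^G)=\Omega^j(E)^G$ and $H^1(E^G)=H^1(E)^G$.

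For a simple abelian variety $A$, let $H^1(E)[A]$ be the sum of the images of all morphisms of Hodge structures $H^1(A,\QQ)\to H^1(E)$. Let $\Omega^1(E)[A]$ be its $(1,0)$-part.

\begin{fact}[Castelnuovo--de Franchis, see \cite{Catanese}]\label{fact: CdF}
Let $\omega,\omega'\in\Omega^1(E)$ be linearly independent, with $\omega\wedge\omega'=0$. Let $L$ be the algebraic closure of $\CC(\omega'/\omega)$ in $E$. Then $L$ is the function field of a curve, and
\[
\Omega^1(L)=\{\eta\in\Omega^1(E):\eta\wedge\omega=0\}.
\]
\end{fact}

In particular, an automorphism of $E$ which preserves a subspace of $\Omega^1(L)$ of dimension at least $2$ preserves $L$.

\begin{fact}[Koll\'ar \cite{Kollar}]\label{fact: Kollar}
Let $\pi:X\to D$ be a surjective morphism from a smooth projective variety of dimension $n$ to a curve. Then $R^j\pi_*\OO_X$ is locally free, and its dual $R^{n-1-j}\pi_*\omega_{X/D}$ is nef. In particular, every direct summand of $R^j\pi_*\OO_X$ has degree at most $0$.
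\end{fact}

\subsection{Numbers of moduli}\label{sec: moduli}
If $Z$ is a curve or an abelian variety, let $t(Z)$ be the least transcendence degree over $\QQ$ of an algebraically closed subfield of $\CC$ over which $Z$ is defined. The following properties are consequences of the rigidity of abelian subvarieties, Torelli's theorem and Riemann's existence theorem, respectively.

\begin{fact}\label{fact: t}\mbox{}
\begin{enumerate}
\item If $P$ is a factor of $A$, then $t(P)\leq t(A)$.
\item If $C$ has genus at least $2$, then $t(J(C))=t(C)$. If $\prod_i Y_i$ is a very general product of curves of genera $g_i$, then $t(\prod_i J(Y_i))=\sum_i(3g_i-3)$.
\item Let $C$ be a curve of genus at least $2$. If $C$ covers a curve of genus $\gamma$ with $r$ branch points, then $t(C)\leq 3\gamma-3+r$.
\end{enumerate}
\end{fact}

Suppose we are given finitely many smooth projective varieties and morphisms between them. Add to these their Albanese varieties, and generators for the groups of homomorphisms between the latter. We can \emph{spread out} these data to smooth projective families over a smooth variety $B/\overline\QQ$, so that the original data form the fibre over a point $0\in B(\CC)$ lying above the generic point. Every morphism of Hodge structures between the groups $H^1$ then remains one near $0$. By generic smoothness, the Kodaira--Spencer map at $0$ of a curve $C$ of genus at least $2$ has rank $t(C)$. For a very general product $\prod_i Y_i$, the map $T_0B\to\bigoplus_i H^1(T_{Y_i})$ is surjective.

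A vector $\xi\in T_0B$ acts by cup product with its Kodaira--Spencer class,
\[
H^{a,b}\longrightarrow H^{a-1,b+1},\qquad \sigma\longmapsto\xi\cdot\sigma.
\]
This is a derivation, and it commutes with all the given morphisms. For a curve $C$ and $\alpha,\beta\in H^0(K_C)$, Serre duality gives
\begin{equation}\label{eqn: IVHS}
\langle\xi\cdot\alpha,\beta\rangle=\langle\xi,\alpha\beta\rangle,
\end{equation}
where on the right we view $\xi$ in $H^1(T_C)=H^0(2K_C)^*$.

\subsection{Primitive solvable groups}\label{sec: groups}
Let $G=V\rtimes H$ be a finite group with $V$ abelian. For a character $\chi$ of $V$, let $H_\chi$ be its stabiliser in $H$. We extend $\chi$ to $V\rtimes H_\chi$ by making it trivial on $H_\chi$. For a complex representation $M$ of $G$, set
\[
M(\chi)=\{x\in M: sx=\chi(s)x\text{ for all }s\in V\rtimes H_\chi\}.
\]

\begin{lemma}\label{lem: trace}
The maps $x\mapsto\sum_{h\in H/H_\chi}hx$ give an isomorphism
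\[
\bigoplus_\chi M(\chi)\xrightarrow{\ \sim\ }M^H,
\]
where $\chi$ runs over representatives of the $H$-orbits of characters of $V$. The summand for $\chi=1$ is $M^G$.
\end{lemma}
\begin{proof}
The space $M$ is the direct sum of its eigenspaces for $V$, and $H$ permutes them. An $H$-invariant vector is determined by one component in each orbit, and that component can be any vector fixed by the stabiliser.
\end{proof}

Let $E/E'$ be a solvable extension of degree greater than $1$ with no intermediate fields, and let $\wt E$ be its Galois closure. By a theorem of Galois (see \cite[Section 2]{PS}), its group is $G=V\rtimes H$, with $E=\wt E^H$. Here $V$ is a vector space over $\FF_p$ for some prime $p$, on which $H$ acts faithfully and irreducibly.

\section{Prym varieties and their moduli}\label{sec: Prym}

\subsection{Covers of odd prime degree}
We will apply the next result twice, so we do not assume that the action in it is faithful or primitive.

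\begin{prop}\label{prop: odd}
Let $V\rtimes H$ act on a function field $\wt E$, where $V$ is an elementary abelian $p$-group and $p$ is odd. Let $A$ be a simple abelian variety of dimension at least $3$, and let $\chi\neq1$ be a character of $V$. For $a\in\FF_p^\times$, set $U_a=\Omega^1(\wt E)[A](\chi^a)$. Suppose that $U_1\neq0$, and that
\[
U_a\wedge U_b=0\quad\text{whenever }a+b\neq0.
\]
Then $\Alb(\wt E^H)$ has a nonzero factor $P$ with $t(P)\leq 2\dim P+1$.
\end{prop}
\begin{proof}
Let $S\subseteq H$ be the stabiliser of the group generated by $\chi$, and let $F=S/H_\chi\subseteq\FF_p^\times$. The group $\Gamma=\FF_p\rtimes F$ acts on the fixed field $\wh E$ of $\ker\chi\rtimes H_\chi$. Let $M$ be the part of $H^1(\wh E)[A]$ on which $\FF_p$ acts without fixed vectors. Its $(1,0)$-part is $U=\bigoplus_aU_a$, so $\dim U\geq3$.

We first show that $U$ comes from a curve. Since $p$ is odd, three elements of $\FF_p^\times$ cannot be pairwise opposite. So there are independent eigenforms $\omega,\omega'\in U$ with $\omega\wedge\omega'=0$. Fact \ref{fact: CdF} gives a subfield $L=\CC(C)$ of $\wh E$, stable under $\FF_p$.

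Suppose that some $\eta\in U_b$ does not lie in $\Omega^1(L)$. Then $\eta$ has nonzero product with every nonzero form in $\Omega^1(L)$, so $U\cap\Omega^1(L)\subseteq U_{-b}$. Thus a generator $s$ of $\FF_p$ acts as a scalar on the $(1,0)$-part of the nonzero rational Hodge structure $M\cap H^1(L)$. This forces $p=3$, and the complex structure on this space is a real linear combination of $1$ and $s$. For any nonzero rational vector $e$ in it, $\QQ e+\QQ se$ is therefore a sub-Hodge structure of rank $2$. This is impossible, as $M$ is a sum of copies of $H^1(A,\QQ)$. Hence $U\subseteq\Omega^1(L)$.

It follows that $\Gamma$ acts on $C$. The action is faithful, since $\FF_p$ acts nontrivially and lies in every nontrivial normal subgroup of $\Gamma$. Let $P$ be the Prym variety of the degree $p$ cover $C/F\to C/\Gamma$. Then
\[
H^1(P,\CC)=\Big(\bigoplus_{a\neq0}H^1(C,\CC)_{\chi^a}\Big)^F,
\]
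where the subscripts denote eigenspaces. This is nonzero, because $F$ permutes the summands freely. The morphism of Hodge structures $\sum_{h\in H/S}h$ embeds $H^1(P,\QQ)$ in $H^1(\wt E^H)$, since its terms take values in disjoint sets of eigenspaces for $V$. So $P$ is a factor of $\Alb(\wt E^H)$.

Let $\gamma$ be the genus of $C/\Gamma$, and $r$ the number of branch points of $C\to C/\Gamma$. A nontrivial element of $\Gamma$ fixes at most one point of $\FF_p$, so each branch point contributes at least $(p-1)/2$ to the ramification of $C/F\to C/\Gamma$. The Riemann--Hurwitz formula gives
\[
2\dim P\geq\frac{p-1}{2}\,(4\gamma-4+r).
\]
Hence $4\gamma-4+r\leq2\dim P$, and Fact \ref{fact: t} gives $t(P)\leq3\gamma-3+r\leq2\dim P+1$.
\end{proof}

\subsection{Double covers}
Let $C\to D$ be a double cover of curves with $r$ branch points. Let $\gamma$ be the genus of $D$, and suppose that the Prym variety $P$ has dimension at least $2$. Superscripts $\pm$ denote the eigenspaces of the involution of $C$. We have
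\begin{equation}\label{eqn: Prym numbers}
\dim P=\gamma-1+\frac r2,\qquad \dim H^0(2K_C)^+=3\gamma-3+r=2\dim P+\gamma-1\leq3\dim P.
\end{equation}
After spreading out, let $W\subseteq H^0(2K_C)^+$ be the annihilator of $T_0B$. It has codimension $t(C)\geq t(P)$, so
\begin{equation}\label{eqn: conormal}
\dim W\leq3\dim P-t(P).
\end{equation}

The second part of the next lemma is contained in \cite{CvdGT}.

\begin{lemma}\label{lem: simple}
If $P$ is not simple, then $t(P)\leq2\dim P+1$. If $\gamma\geq2$ and $J(D)$ is not simple, then $t(D)\leq2\gamma-2$.
\end{lemma}
\begin{proof}
Two complementary abelian subvarieties of $P$ give a decomposition $H^0(K_C)^-=U_1\oplus U_2$. They remain orthogonal in the family, so $U_1U_2\subseteq W$ by \eqref{eqn: IVHS}. By Hopf's lemma \cite[Chapter III]{ACGH}, these products span a space of dimension at least $\dim U_1+\dim U_2-1=\dim P-1$. Now apply \eqref{eqn: conormal}. The same argument for $D$ gives $t(D)\leq(3\gamma-3)-(\gamma-1)$.
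\end{proof}

\begin{lemma}\label{lem: D}
Suppose that $P\sim J(Y)$, where $Y$ is a very general curve of genus $g\geq7$. Then $\gamma\geq5$ and $t(D)\geq2\gamma+2$. In particular, $D$ is not hyperelliptic and $J(D)$ is simple.
\end{lemma}
\begin{proof}
Fact \ref{fact: t} and \eqref{eqn: Prym numbers} give $3g-3\leq2g+\gamma-1$, so $\gamma\geq g-2$. The cover is determined up to finitely many choices by $D$ and the $r=2g-2\gamma+2$ branch points. Therefore
\[
t(D)\geq3g-3-r=2\gamma+g-5\geq2\gamma+2.
\]
Hyperelliptic curves have $t\leq2\gamma-1$, and simplicity follows from Lemma \ref{lem: simple}.
\end{proof}

The rest of this section is needed only for case (b) of Theorem \ref{intro: main}. The following is a special case of a known description of deformations of small rank \cite{Ginensky,CFP}. We recall its proof.

\begin{lemma}\label{lem: low rank}
Let $Y$ be a very general curve of genus $g\geq11$. Suppose that $\xi\in H^1(T_Y)$ acts on $H^0(K_Y)$ with rank $d\leq4$. Then its kernel is $H^0(K_Y-Z)$ for a unique effective divisor $Z$ of degree $d$.
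\end{lemma}
\begin{proof}
The class $\xi$ defines an extension $0\to\OO_Y\to\mathcal E\to K_Y\to0$ with $h^0(\mathcal E)=g+1-d$. The decomposable tensors in $\bigwedge^2H^0(\mathcal E)$ form a cone of dimension $2(g+1-d)-3>g$, so a nonzero one maps to zero in $H^0(K_Y)$. This gives a line subbundle $\mathcal A\subset\mathcal E$ with $h^0(\mathcal A)\geq2$. Moreover
\[
h^0(\mathcal A)+h^1(\mathcal A)\geq h^0(\mathcal E)=g+1-d.
\]
As $Y$ has Clifford index at least $5$, we get $h^1(\mathcal A)\leq1$. The map $\mathcal A\to K_Y$ is nonzero, so $\mathcal A=K_Y-Z$ with $Z$ effective and $h^0(Z)=1$. Then $g-\deg Z=h^0(\mathcal A)\geq g-d$. Since $H^0(\mathcal A)$ lies in the kernel of $\xi$, equality holds. Finally, $Y$ has gonality greater than $5$, so $Z$ is the base divisor of this kernel.
\end{proof}

\begin{prop}\label{prop: not Prym}
If $Y$ is a very general curve of genus $g\geq11$, then $P\not\sim J(Y)$.
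\end{prop}
\begin{proof}
Suppose that $P\sim J(Y)$, and identify $U=H^0(K_Y)$ with $H^0(K_C)^-$. By \eqref{eqn: conormal} we have $\dim W\leq3$. The forms in $U$ map $C$, through $D$, onto an irreducible nondegenerate curve $D'\subset\PP(U^*)$, which may be singular. Let $I\subset\Sym^2U$ be the space of quadrics containing the canonical curve of $Y$.

Since $J(Y)$ has endomorphism ring $\ZZ$, the two polarisations are proportional. Applying \eqref{eqn: IVHS} to both $Y$ and $C$, we see that multiplication $\Sym^2U\to H^0(2K_C)^+$ maps $I$ into $W$. Thus $I$ restricts to a space of dimension $d-1$ on $D'$, for some $1\leq d\leq4$.

Let $x_1,\dots,x_d\in U^*$ represent general points of $D'$. Any $d-1$ of these points impose independent conditions on $I$. So there are nonzero scalars $c_a$ such that the tensor $\sum_ac_ax_a^2$ annihilates $I$. By Max Noether's theorem, this tensor is given by some $\xi\in H^1(T_Y)$, and it has rank $d$. By Lemma \ref{lem: low rank}, the span of the $x_a$ is the span of a unique divisor of degree $d$ on $Y$. We obtain a rational map $D^d\dashrightarrow\Sym^dY$. It is generically finite, because a proper linear subspace meets $D'$ in finitely many points. Hence it is dominant, and $J(Y)$ is a factor of $J(D)$. By Lemma \ref{lem: D}, we get $J(D)\sim J(Y)\sim P$.

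Let $\psi:H^0(K_C)^-\to H^0(K_C)^+$ be induced by such an isogeny. Comparing polarisations and using \eqref{eqn: IVHS} again, there is a constant $c\neq0$ such that
\[
(\psi\alpha)^2-c^2\alpha^2=(\psi\alpha-c\alpha)(\psi\alpha+c\alpha)\in W\quad\text{for all }\alpha\in U.
\]
Both factors are nonzero if $\alpha\neq0$. So we have at most three quadratic forms on $U$ with no common nontrivial zero, which is impossible as $\dim U>3$.
\end{proof}

\section{Main results}\label{sec: main}
Let $Y=Y_1\times\dots\times Y_k$ be a very general product of curves of genera $g_i\geq7$. Let $E$ be a function field containing $\CC(Y)$, such that
\begin{equation}\label{eqn: hypothesis}
\Omega^j(E)=\Omega^j(\CC(Y))\quad\text{for }j=1,2,3.
\end{equation}
In Sections \ref{sec: vanishing} and \ref{sec: pencil} we fix $E/E'$, $\wt E$ and $G=V\rtimes H$ as in Section \ref{sec: groups}. Let $\wt X$ be a smooth projective model of $\wt E$ on which $G$ acts. It has a morphism to $Y$. We spread out, and restrict to a small polydisc $\Delta$ through $0$ such that the Kodaira--Spencer map identifies
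\[
T_0\Delta=T_1\oplus\dots\oplus T_k,\qquad T_l=H^1(T_{Y_l}).
\]
Let $\mathcal X\to\Delta$ be the resulting deformation of $\wt X$, with its fibrewise action of $G$. Note that $T_l$ annihilates $\Omega^1(\wt E)[J(Y_i)]$ whenever $l\neq i$.

\subsection{A vanishing lemma}\label{sec: vanishing}
If $k=1$, then Lemma \ref{lem: trace} and \eqref{eqn: hypothesis} give $\Omega^j(\wt E)(\chi)=0$ for $j=2,3$ and every $\chi$. For general $k$ we use the following substitute.

\begin{lemma}\label{lem: vanishing}
Let $j\in\{2,3\}$ and $\sigma\in\Omega^j(\wt E)(\chi)$. Suppose there are an index $i$ and a vector $\xi\in T_i$, possibly zero, such that
\[
\xi'\cdot\sigma\in\xi\cdot\Omega^j(\wt E)(\chi)\quad\text{for all }l\neq i\text{ and all }\xi'\in T_l.
\]
Then $\sigma=0$.
\end{lemma}
\begin{proof}
The map of Lemma \ref{lem: trace} is injective on $H^j(\wt X,\CC)(\chi)$, and so is pullback on $H^j(Y,\CC)$. Both commute with the action of $T_0\Delta$. By \eqref{eqn: hypothesis}, it is therefore enough to prove the same statement for
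\[
H^{j,0}(Y)=\bigoplus_{|S|=j}\ \bigotimes_{l\in S}H^{1,0}(Y_l).
\]
Let $\sigma_S$ be a component of $\sigma$, and choose $l\in S$ with $l\neq i$. For $\xi'\in T_l$, the class $\xi'\cdot\sigma_S$ is a K\"unneth component of $\xi'\cdot\sigma$ whose only antiholomorphic factor is in position $l$. Classes in the image of $\xi$ have their antiholomorphic factor in position $i$. So $\xi'\cdot\sigma_S=0$ for all $\xi'\in T_l$. The map $H^{1,0}(Y_l)\to\Hom(T_l,H^{0,1}(Y_l))$ is injective by \eqref{eqn: IVHS}, so $\sigma_S=0$.
\end{proof}

Taking $\xi=0$, we obtain the following.

\begin{cor}\label{cor: products}
A product of two or three forms in $\Omega^1(\wt E)[J(Y_i)]$ vanishes if it lies in $\Omega^j(\wt E)(\chi)$ for some character $\chi$.
\end{cor}

\subsection{Eigenforms for characters of order two}\label{sec: pencil}
When $p=2$, the product of two forms in $\Omega^1(\wt E)(\chi)$ is fixed by $V\rtimes H_\chi$, but not necessarily by $G$. So Corollary \ref{cor: products} does not apply to it. We now show that it vanishes nonetheless.

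\begin{prop}\label{prop: pencil}
Suppose that $p=2$ and $\chi\neq1$. Let $U=\Omega^1(\wt E)[J(Y_i)](\chi)$. Then $U\wedge U=0$.
\end{prop}
\begin{proof}
Write $g=g_i$ and $\Gamma=V\rtimes H_\chi$, and suppose that $U\wedge U\neq0$. As $\chi$ takes the values $\pm1$, the space $U$ is the $(1,0)$-part of a rational Hodge structure. By Lemma \ref{lem: trace} and \eqref{eqn: hypothesis}, this Hodge structure is isomorphic to $H^1(Y_i,\QQ)$, and it remains so over $\Delta$.

Let $\alpha=(\alpha_1,\dots,\alpha_g)$ be a normalised basis of differentials on the deformation of $Y_i$, with symmetric period matrix $\tau=\tau(b)$ for $b\in\Delta$. Write $\dot\tau_\xi$ for the derivative of $\tau$ along $\xi\in T_0\Delta$. It vanishes for $\xi\in T_l$ with $l\neq i$. For $\xi\in T_i$, it is a fixed nonzero multiple of the matrix $(\langle\xi,\alpha_a\alpha_{a'}\rangle)_{a,a'}$.

Let $\omega=(\omega_1,\dots,\omega_g)$ be the corresponding holomorphic $1$-forms on the fibres of $\mathcal X\to\Delta$. For a loop $\delta$, we have
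\begin{equation}\label{eqn: periods}
\int_\delta\omega=m(\delta)+\tau\, n(\delta),
\end{equation}
where $m(\delta),n(\delta)\in\QQ^g$ do not depend on $b$. Choose a holomorphic section $x_0$ of $\mathcal X\to\Delta$. For $x$ in the fibre over $b$, set
\[
z(x)=\frac1{|\Gamma|}\sum_{s\in\Gamma}\chi(s)\int_{x_0(b)}^{sx}\omega\ \in\CC^g.
\]
This is a multivalued holomorphic function on $\mathcal X$, whose differential along the fibres is $\omega$. Its branches differ by functions $m+\tau n$ with $m,n\in\QQ^g$, and $z\circ s=\chi(s)z$ up to such functions. Continuation along $\delta$ adds the period \eqref{eqn: periods}.

Since $\chi^3=\chi$, Corollary \ref{cor: products} gives $U\wedge U\wedge U=0$. So for general $x\in\wt X$, the subspace
\[
\Pi_x=\omega(T_x\wt X)\subset\CC^g
\]
has dimension exactly $2$. Given a branch of $z$ near $x$, define a linear map
\[
\Phi_x:T_i\to\CC^g/\Pi_x,\qquad\xi\mapsto dz(v),
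\]
where $v\in T_x\mathcal X$ is any lift of $\xi$.

\textbf{Step 1.} \emph{If the image of $\dot\tau_\xi$ meets $\Pi_x$ trivially, then $\Phi_x(\xi)$ lies in that image modulo $\Pi_x$.}

Let $T'=\CC\xi\oplus\bigoplus_{l\neq i}T_l$, and let $\mathcal T\subseteq T\mathcal X|_{\wt X}$ be the bundle of vectors lying over $T'$. For $c\in\ker\dot\tau_\xi$, the functions $c\cdot(m+\tau n)$ have zero derivative along $T'$. So $\theta_c=c\cdot dz$ is a single-valued section of $\mathcal T^*$, on which $\Gamma$ acts by $\chi$.

Let $\Theta=\theta_{c_1}\wedge\theta_{c_2}\wedge\theta_{c_3}$, for three such vectors. Its restriction to $T\wt X$ is zero. Hence, for $\eta\in T'$, contracting $\Theta$ with local lifts of $\eta$ gives a well-defined form
\[
\sigma_\eta\in\Omega^2(\wt E)(\chi).
\]
The bundle $\bigwedge^3\mathcal T^*$ is filtered with quotients $\bigwedge^aT'^*\otimes\Omega^{3-a}_{\wt X}$, and $\eta\mapsto\sigma_\eta$ is the image of the global section $\Theta$ in the quotient with $a=1$. It is therefore killed by the connecting map
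\[
T'^*\otimes H^0(\Omega^2_{\wt X})\longrightarrow{\textstyle\bigwedge^2}T'^*\otimes H^1(\Omega^1_{\wt X}),
\]
which is induced by the Kodaira--Spencer class. This says that $\eta\cdot\sigma_\xi=\xi\cdot\sigma_\eta$ for all $\eta\in T'$. By Lemma \ref{lem: vanishing}, we get $\sigma_\xi=0$.

As $c_1,c_2,c_3$ were arbitrary, $\Pi_x$ and $dz(v)$ span a space of dimension at most $2$ in $(\ker\dot\tau_\xi)^*=\CC^g/\operatorname{im}\dot\tau_\xi$. This proves Step 1.

\textbf{Step 2.} \emph{Let $Z_x$ be the base divisor of the subspace $\Pi_x^\perp\subset H^0(K_{Y_i})$. Then $\deg Z_x\leq1$ for general $x$.}

The curve $Y_i$ is neither hyperelliptic nor trigonal, so $\deg Z_x\leq2$. Suppose that equality holds for general $x$. Then $x\mapsto Z_x$ gives a $\Gamma$-invariant map
\[
\wt X\dashrightarrow\Sym^2Y_i\hookrightarrow J(Y_i).
\]
Let $\beta$ be the pullback of a $1$-form on $J(Y_i)$. Each $\beta\wedge\omega_a$ lies in $\Omega^2(\wt E)(\chi)$, so it vanishes by Corollary \ref{cor: products}. Since $\omega$ has rank $2$, this forces $\beta=0$. So $Z_x$ is constant, and hence so is its span $\Pi_x$. This contradicts the linear independence of $\omega_1,\dots,\omega_g$.

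\textbf{Step 3.} \emph{For general $x$, there is $\lambda(x)\in\CC^g$ with $\Phi_x(\xi)=\dot\tau_\xi\lambda(x)$ for all $\xi\in T_i$.}

Since $T_i=H^0(2K_{Y_i})^*$, we may view $\Phi_x$ as a quadratic differential on $Y_i$ with values in $\CC^g/\Pi_x$. Let $\bar\alpha$ be the reduction of $\alpha$ modulo $\Pi_x$. Its divisor of zeros is $Z_x$. For $y\in Y_i$, let $\xi_y\in T_i$ be evaluation at $y$ in a local coordinate. The image of $\dot\tau_{\xi_y}$ is spanned by $\alpha(y)$. By Step 1, the vector $\Phi_x(y)$ is a multiple of $\bar\alpha(y)$ for all $y$ outside $Z_x$. Thus $\Phi_x=\mu\bar\alpha$ for a meromorphic differential $\mu$ with poles bounded by $Z_x$. By Step 2 and the residue theorem, $\mu$ is holomorphic. Up to a fixed constant, its coordinates in the basis $\alpha$ give $\lambda(x)$.

\textbf{Step 4.} \emph{Conclusion.}

Choose a birational morphism $X_1\to\wt X$, with $X_1$ smooth and projective, such that the planes $\Pi_x$ extend to a subbundle $\Pi\subset\OO_{X_1}^g$. By continuity, $\Pi$ contains the values of $\omega$ everywhere. Hence $\Phi$ extends to a multivalued holomorphic section of $\Hom(T_i,\OO_{X_1}^g/\Pi)$. Consider the map of vector bundles
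\[
\OO_{X_1}^g\longrightarrow\Hom(T_i,\OO_{X_1}^g/\Pi),\qquad\lambda\longmapsto(\xi\mapsto\dot\tau_\xi\lambda).
\]
It is injective on every fibre. Indeed, $\dot\tau_{\xi_y}\lambda$ is proportional to $(\alpha(y)\cdot\lambda)\,\alpha(y)$, which lies outside any given plane if $\lambda\neq0$ and $y$ is general. So its image is a subbundle, and by Step 3 this subbundle contains $\Phi$.

It follows that $\lambda$ is a holomorphic function on the universal cover of $X_1$. By \eqref{eqn: periods}, continuation along a loop $\delta$ adds $n(\delta)\in\QQ^g$ to it. Its imaginary part is then a single-valued pluriharmonic function on the compact manifold $X_1$. So $\lambda$ is constant, and $n(\delta)=0$ for all $\delta$. But then $\omega$ has real periods, which forces $\omega=0$. This is a contradiction.
\end{proof}

\subsection{Results on solvable maps}

\begin{thm}\label{thm: main}
Let $Y$ satisfy (a) or (b) of Theorem \ref{intro: main}, and let $E\supseteq\CC(Y)$ be a function field satisfying \eqref{eqn: hypothesis}. If $E/E'$ is a finite extension of function fields with solvable Galois closure, then $\CC(Y)\subseteq E'$.
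\end{thm}
\begin{proof}
Every field between $\CC(Y)$ and $E$ satisfies \eqref{eqn: hypothesis}. By induction on the degree, we may therefore assume that $E/E'$ has degree greater than $1$ and no intermediate fields. We use the notation fixed at the start of this section.

The ratios of holomorphic differentials on $Y_i$ generate $\CC(Y_i)$, so it suffices to show that $\Omega^1(E')=\Omega^1(E)$. Suppose not. By Lemma \ref{lem: trace}, there are an index $i$ and a character $\chi\neq1$ such that
\[
U=\Omega^1(\wt E)[J(Y_i)](\chi)\neq0.
\]
Every nonzero factor $P$ of $\Alb(E)$ is isogenous to a product of some of the $J(Y_l)$. Since $3g_l-3\geq2g_l+4$, Fact \ref{fact: t} gives
\begin{equation}\label{eqn: many moduli}
t(P)\geq2\dim P+4.
\end{equation}

\textbf{Case 1:} $p$ is odd.

The nontrivial powers of $\chi$ all have the same stabiliser in $H$. So Corollary \ref{cor: products} shows that the hypothesis of Proposition \ref{prop: odd} holds with $A=J(Y_i)$. Its conclusion contradicts \eqref{eqn: many moduli}.

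\smallskip
From now on, let $p=2$. Let $\wh E$ and $E_\chi$ be the fixed fields of $\ker\chi\rtimes H_\chi$ and $V\rtimes H_\chi$, respectively. Then $\wh E/E_\chi$ is a quadratic extension, and $\Omega^j(\wh E)^-=\Omega^j(\wt E)(\chi)$. By Proposition \ref{prop: pencil} and Fact \ref{fact: CdF}, the forms in $U$ come from a curve $C$, whose function field is algebraically closed in $\wh E$. The involution of $\wh E$ acts nontrivially on $C$. Let $D$ be the quotient, and let $P$ be the Prym variety of $C\to D$. By Lemma \ref{lem: trace}, $P$ is a factor of $\Alb(E)$, and it has $J(Y_i)$ as a factor. It is simple by \eqref{eqn: many moduli} and Lemma \ref{lem: simple}. Therefore $P\sim J(Y_i)$.

\textbf{Case 2:} $p=2$ and $k\geq2$.

Here $g_i\geq11$, so this contradicts Proposition \ref{prop: not Prym}.

\textbf{Case 3:} $p=2$ and $k=1$.

Let $\gamma$ be the genus of $D$. By Lemma \ref{lem: D}, we have $\gamma\geq5$ and $t(D)\geq2\gamma+2$, the curve $D$ is not hyperelliptic, and $J(D)$ is simple. We claim that
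\begin{equation}\label{eqn: claim}
\Alb(E_\chi)\sim J(D)\quad\text{and}\quad\Omega^2(E_\chi)=0.
\end{equation}
Let $\wh X$ be a smooth projective model of $\wh E$ on which the involution acts, and let $\pi:\wh X\to D$ be the induced map. Write $R^j\pi_*\OO_{\wh X}=\mathcal R^j_+\oplus\mathcal R^j_-$. The involution swaps the two components of a general fibre of $\pi$, so these two bundles have the same rank. For $j=1,2$, the Leray spectral sequence embeds $H^1(D,\mathcal R^j_-)$ in $H^{j+1}(\wh X,\OO)^-$. The latter is conjugate to $\Omega^{j+1}(\wt E)(\chi)$, which is zero because $k=1$. Riemann--Roch and Fact \ref{fact: Kollar} now give
\[
0=h^1(D,\mathcal R^j_-)\geq(\gamma-1)\rk\mathcal R^j_--\deg\mathcal R^j_-\geq(\gamma-1)\rk\mathcal R^j_-.
\]
So $R^1\pi_*\OO_{\wh X}=R^2\pi_*\OO_{\wh X}=0$. As $\mathcal R^0_+=\OO_D$, we get $H^1(\wh X,\OO)^+=H^1(D,\OO)$ and $H^2(\wh X,\OO)^+=0$. This proves \eqref{eqn: claim}.

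Since $J(Y)$ is simple and $\Omega^1(E')\neq\Omega^1(E)$, we have $\Omega^1(E')=0$. So $E_\chi\neq E'$, and $H$ is nontrivial. Let $N$ be a minimal normal subgroup of $H$. As $H$ is solvable, $N$ is an elementary abelian $\ell$-group for some prime $\ell$. The characters of $V$ fixed by $N$ form a proper $H$-submodule of the dual of $V$, so $N$ fixes no nontrivial character. In particular $\ell$ is odd.

The group $N$ does not fix all the $1$-forms of $D$. Otherwise it would fix $\CC(D)$ pointwise, as $D$ is not hyperelliptic. Write $\CC(C)=\CC(D)(u)$ with $u^2\in\CC(D)$, so that $V$ acts on $u$ by $\chi$. Every element of $N$ would send $u$ to $\pm u$, and would therefore fix $\chi$.

Now let $N\rtimes H_\chi$ act on $\wt E^V$ through $H$. The fixed field of $H_\chi$ is $E_\chi$. By the previous paragraph and Lemma \ref{lem: trace}, there is a character $\nu\neq1$ of $N$ with
\[
\Omega^1(\wt E^V)[J(D)](\nu)\neq0.
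\]
By the same lemma and \eqref{eqn: claim}, we have $\Omega^2(\wt E^V)(\nu^a)=0$ for all $a$. So Proposition \ref{prop: odd} applies to this action, with $A=J(D)$. Since $\Alb(E_\chi)\sim J(D)$ is simple, it gives $t(D)\leq2\gamma+1$. This contradicts $t(D)\geq2\gamma+2$.
\end{proof}

\begin{cor}\label{cor: stable}
Let $Y$ and $f:X\to Y$ be as in Theorem \ref{intro: main}. Then $X\times\PP^m$ is not uniformized by radicals for any $m\geq0$. If $Y$ is a very general curve of genus $g\geq2$, then $Y\times\PP^m$ is uniformized by radicals if and only if $g\leq6$.
\end{cor}
\begin{proof}
The function field of $X\times\PP^m$ satisfies \eqref{eqn: hypothesis}. By Theorem \ref{thm: main}, the target of any solvable map from it dominates $Y$, so it is not rational. If $g\leq6$, a map $Y\to\PP^1$ of degree at most $4$ gives a solvable map $Y\times\PP^m\to\PP^1\times\PP^m$.
\end{proof}

\section{Examples}\label{sec: examples}
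In both examples $G=S_4$, with $V=\FF_2^2$ and $H=S_3$. The three nontrivial characters of $V$ correspond to the three ways of splitting a fibre into two pairs.

\subsection*{Example 1}
Let $Y$ be a smooth plane quartic, and let $X$ be the variety of pairs $(y,\Lambda)$, where $\Lambda$ is a line through $y\in Y$. Then $X$ is birational to $Y\times\PP^1$, and its projection to the dual plane has degree $4$ and monodromy group $S_4$. The Galois closure parametrises ordered collinear quadruples $(y_1,\dots,y_4)$. The eigenforms for $\chi$ are pulled back from $J(Y)$ along
\[
(y_1,\dots,y_4)\longmapsto y_1+y_2-y_3-y_4=2(y_1+y_2)-K_Y.
\]
The image of this map is a surface. So Proposition \ref{prop: pencil} fails in genus $3$, where the divisor $Z_x$ of Step 2 has degree $4$. In particular, a primitive solvable map from $Y\times\PP^1$ need not come from a map of curves.

\subsection*{Example 2}
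Let $Y\to\PP^1$ be a simply branched cover of degree $4$, where $Y$ has genus $g$. Then $C\to D$ is an \'etale double cover of a trigonal curve of genus $\gamma=g+1$, with Prym variety $J(Y)$ \cite{Recillas}. In Case 3 of the proof of Theorem \ref{thm: main}, we have $N=\ZZ/3\ZZ$, and the two bounds on $t(D)$ become
\[
3g-3\leq t(D)\leq2g+3.
\]
For a very general curve of genus $6$, both are equalities. For $g\geq7$ they are incompatible.

\end{document}
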